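\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{times}

\newcommand{\rz}{\mathbb{R}}
\newcommand{\cz}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bk}{\mathbf{k}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\WF}{WF}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title{The Reeh-Schlieder Property for Quantum Fields on Arbitrary Smooth Spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
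\noindent
We show that a generic Hadamard state of a linear quantum field has the Reeh-Schlieder property for all open regions, with no symmetry or analyticity of the spacetime. In particular the Klein-Gordon, Dirac and Proca fields have pure quasifree Hadamard states with this property on every globally hyperbolic spacetime. For the Klein-Gordon field, a ground- or KMS-state prepared in a stationary past keeps the property for a generic continuation of the metric, but an arbitrarily small compactly supported perturbation of Minkowski spacetime can destroy it. We also show that the timelike tube theorem fails for smooth metrics.
\end{abstract}

{\small \bf Mathematics Subject Classification (2020):} 81T05, 81T20, 35A18, 35B60

\section{Introduction}

The vacuum of a quantum field in Minkowski spacetime is cyclic for the algebra of every nonvoid open region (\cite{RS}). This is the property on which the use of modular theory in quantum field theory rests. A curved spacetime has in general no vacuum, and the physical states of a linear field are taken to be the Hadamard states, which are characterized by a condition on the wavefront set of the two-point function (\cite{Rad}). One would therefore like to know whether there are Hadamard states with the Reeh-Schlieder property.

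This is known in two situations. The first is that of a time symmetry. After Verch had treated the ultrastatic case (\cite{Verch}), Strohmaier proved the property for ground- and KMS-states of linear fields on stationary spacetimes, the states being quasifree in the bosonic case (\cite{Stro}). He deduced it from an analog of Borchers' timelike tube theorem (\cite{Bor}). The second situation is that of a real analytic spacetime. There the property follows from an analytic microlocal spectrum condition (\cite{SVW}, see also \cite{SW}), and G\'erard and Wrochna constructed pure states of the Klein-Gordon field which satisfy this condition (\cite{GW}).

For general globally hyperbolic spacetimes the closest result is due to Sanders (\cite{San1}, see \cite{Dap} for higher spin). By deforming the spacetime he obtained, for each given region, a Hadamard state which is cyclic for that region. He also obtained states which are cyclic for all regions, but these are not known to be Hadamard. He left open whether both requirements can be met at once, and whether the deformation of a Reeh-Schlieder state is again such a state.

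We will answer both questions. Our main theorem (theorem \ref{main}) states that the states with the Reeh-Schlieder property form a dense $G_\delta$-set in the space of all Hadamard states. The same is true within the quasifree and within the pure quasifree Hadamard states, where the approximation can also be made in norm. The only assumption on the field is that its commutator, or anticommutator, is singular in every open region. Neither a field equation nor global hyperbolicity is used. It follows that the Klein-Gordon, Dirac and Proca fields have pure quasifree Hadamard states with the Reeh-Schlieder property on every globally hyperbolic spacetime (corollary \ref{final}).

The proof does not go through unique continuation. The Hadamard condition provides, in every region, field operators which annihilate the state up to a rapidly decreasing error. A very small Bogoliubov transformation makes a large multiple of such an operator act on the state like a prescribed field operator located anywhere else. Baire's theorem then takes care of all regions at once. The one-sided wavefront set of the vector-valued distribution $\Phi(\cdot)\Omega$, which we use here, goes back to \cite{SVW}. Category arguments for cyclic vectors go back to Dixmier and Mar\'echal (\cite{DM}) and underlie Sanders' result. They work in the Hilbert space norm, which does not control the Hadamard condition.

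For the Klein-Gordon field we then return to the distinguished states of \cite{Stro} and ask how much of the stationarity is needed. If the spacetime is stationary only in the past, the evolved quasifree ground- and KMS-states have the Reeh-Schlieder property for a generic metric (theorem \ref{generic}). The word generic cannot be dropped: the in-vacuum loses the property under suitable, arbitrarily small, compactly supported perturbations of the Minkowski metric (theorem \ref{invac}).

Finally we show that the tube theorem does not extend to smooth metrics, even to time-periodic ones arbitrarily close to the flat metric (theorem \ref{slab} and corollary \ref{tube}). This question was posed by Strohmaier and Witten (\cite{SW}). The counterexamples to unique continuation for the wave equation in \cite{Kum,AB} require lower order terms. Ours is for the Klein-Gordon operator of a metric, and it adapts the method of alternating modes developed for elliptic equations by Pli\'s, Miller and Filonov (\cite{Plis,Mil,Fil}). Interacting fields are not treated in this paper.

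\section{Linear field theories and their quantization}

Throughout, $M$ is a smooth, second countable, time-oriented Lorentzian manifold of dimension $n\ge2$ and signature $(1,-1,\ldots,-1)$. Let $E$ be a smooth complex vector bundle over $M$ with a fibrewise conjugation $f\mapsto\bar f$. We write $\Gamma(E)$ for the smooth sections, $\Gamma_0(E)$ for those of compact support, and $\Gamma_0(E,\cO)$ for those of compact support in the open set $\cO$. The metric volume identifies $\Gamma(E^*)$ with a space of distributions.

\subsection{Field algebras}

We treat both statistics together, with $\epsilon=1$ for bosons and $\epsilon=-1$ for fermions.

\begin{definition}
A linear field theory on $M$ is a triple $(E,\epsilon,\Delta)$, where $\Delta$ is a bidistribution on $\Gamma_0(E)\times\Gamma_0(E)$ such that $\Delta(h,f)=-\epsilon\Delta(f,h)$ and the form $\Delta(\bar f,h)$ is hermitian. In the fermionic case this form is required to be positive semidefinite. The theory is called nowhere smooth if there is no nonvoid open set $\cO$ such that $\Delta$ is smooth on $\cO\times\cO$.
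\end{definition}

The field algebra $\cA$ is the unital $*$-algebra generated by symbols $\Phi(f)$, linear in $f\in\Gamma_0(E)$, with the relations
\begin{gather*}
 \Phi(f)^*=\Phi(\bar f),\qquad \Phi(f)\Phi(h)-\epsilon\,\Phi(h)\Phi(f)=\Delta(f,h)\mathbf 1,\\
 \Phi(f)=0\quad\textrm{if}\quad\Delta(f,\cdot)=0 .
\end{gather*}
The last relation contains the field equation, if there is one. We denote by $\cF$ the corresponding $C^*$-algebra. For fermions it is the CAR-algebra completing $\cA$. For bosons it is generated by Weyl operators $W(f)$, with $f$ real and symplectic form $-i\Delta$ (see \cite{Araki,BR}). The sections in $\Gamma_0(E,\cO)$ generate unital subalgebras $\cA(\cO)$ and $\cF(\cO)$.

A state $\omega$ over $\cA$ is determined by the functions $\omega_p(f_1,\ldots,f_p)=\omega(\Phi(f_1)\cdots\Phi(f_p))$, or by their truncated parts $\omega_p^T$. In the fermionic case all states are assumed to be even. We put $\|a\|_\omega=\omega(a^*a)^{1/2}$, which is the norm of $a\Omega$ in the GNS-representation.

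\begin{definition}
A state $\omega$ has the Reeh-Schlieder property if $\cA(\cO)$ is dense in $\cA$ with respect to $\|\cdot\|_\omega$ for each nonvoid open set $\cO\subset M$.
\end{definition}

A state is quasifree if $\omega_p^T=0$ for $p\ne2$. It then defines a state over $\cF$ as well, and we call it pure if the latter is pure. Its GNS-space is the Fock space over the closure $H$ of the range of $Kf:=\Phi(f)\Omega$, and $\Phi(f)=a^*(Kf)+a(K\bar f)$ (see \cite{Araki,KW}). Both $\cA(\cO)\Omega$ and $\cF(\cO)\Omega$ have as closure the Fock space over the closure of $K\Gamma_0(E,\cO)$. Hence for a quasifree state the Reeh-Schlieder property is equivalent to the density of $K\Gamma_0(E,\cO)$ in $H$ for all $\cO\neq\emptyset$. It is also equivalent to the cyclicity of $\Omega$ for all local von Neumann algebras, which is the definition used in \cite{Stro}.

\subsection{Hadamard states}

Let $V_+\subset T^*M$ be the set of nonzero future directed causal covectors and $V_-=-V_+$.

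\begin{definition}
A state $\omega$ over $\cA$ is a Hadamard state if all $\omega_p$ are distributions, $\WF(\omega_2)\subset V_+\times V_-$, and $\omega_p^T$ is smooth for $p\ne2$.
\end{definition}

For the usual fields the last condition follows from the others (\cite{HR,San2,Few}). We need two standard consequences of the definition. First, no element of $\WF(\omega_2)$ has a vanishing component. By \cite[Theorem 8.2.12]{Hor} and the closed graph theorem,
\begin{equation}\label{smoothing}
 f\mapsto\omega_2(f,\cdot),\qquad f\mapsto\omega_2(\cdot,f),\qquad f\mapsto\Delta(\cdot,f)
\end{equation}
are therefore continuous maps $\Gamma_0(E)\to\Gamma(E^*)$. Second, the difference of two Hadamard two-point functions is symmetric or antisymmetric. Its wavefront set thus lies in $(V_+\times V_-)\cap(V_-\times V_+)=\emptyset$, and it is smooth.

Let $\cS$ be the set of Hadamard states, $\cS_q$ the subset of quasifree ones and $\cS_{pq}$ the subset of pure quasifree ones. We give $\cS$ the topology in which $\omega^{(j)}\to\omega$ means that the smooth kernels $\omega_p^{(j)T}-\omega_p^T$ tend to zero in $C^\infty(M^p)$ for every $p$. The functions $\omega\mapsto\omega(a)$, $a\in\cA$, are continuous. On $\cS_q$ we also consider the \emph{fine topology}, in which one requires in addition that $\|\omega^{(j)}-\omega\|\to0$ in the dual of $\cF$.

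\begin{lem}\label{complete}
$\cS$ is completely metrizable. So are $\cS_q$ and $\cS_{pq}$ with the fine topology.
\end{lem}

\begin{proof}
Subtracting the truncated functions of a fixed Hadamard state embeds $\cS$ into a countable product of Fr\'echet spaces of smooth sections. The image is closed, because pointwise limits of states are states. Clearly $\cS_q$ is closed in $\cS$. Add the norm distance to a complete metric on $\cS_q$. A Cauchy sequence for the sum converges in $\cS_q$ and also in norm. The two limits agree on Weyl operators, respectively on $\cA$, and so they coincide.

Two pure states at distance less than $2$ are vector states in the same irreducible representation (\cite{GK}). The vector states of an irreducible representation form a norm closed set, as the rank one projections are closed in trace norm. Hence $\cS_{pq}$ is finely closed in $\cS_q$.
\end{proof}

\section{The Reeh-Schlieder property for Hadamard states}

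In this section $(E,\epsilon,\Delta)$ is a nowhere smooth linear field theory.

\subsection{Approximate annihilators}

Let $\lambda_k\to\infty$. A sequence of numbers or vectors is called \emph{moderate} if its norm is $O(\lambda_k^L)$ for some $L$, and \emph{negligible} if this holds for all $L\in\rz$. For smooth sections we apply these words to every $C^r$-norm on every compact set. For test sections we require moreover that the supports stay in a fixed compact set. A distribution evaluated on moderate test sections is moderate, and the result is negligible if one of the arguments is negligible.

\begin{lem}\label{annih}
Let $\omega\in\cS$ and let $\cO$ be open and nonvoid. There are $\lambda_k\to\infty$ and a moderate sequence $f_k\in\Gamma_0(E,\cO)$ such that
\begin{enumerate}
 \item $\Delta(f_k,\bar f_k)=1$,
 \item $\|\Phi(f_k)\|_\omega$ is negligible,
 \item $\Delta(f_k,f_k)$ is negligible, and so is $\Delta(f_k,h)$ for each fixed $h\in\Gamma_0(E)$.
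\end{enumerate}
\end{lem}

\begin{proof}
We may shrink $\cO$ to a chart over which $E$ is trivial and in which $\xi_0>0$ on $V_+$. For $v\in\Gamma_0(E,\cO)$ and $\xi\in\rz^n$ put $v_\xi=e^{i\xi\cdot x}v$. Then $\|\Phi(v_\xi)\|^2_\omega=\omega_2(\bar v_{-\xi},v_\xi)$ is a localized Fourier transform of $\omega_2$ at $(\xi,-\xi)$. By the Hadamard condition it decreases rapidly on the closed half-space $\xi_0\le0$.

Suppose that it decreases rapidly on all of $\rz^n$, for every $v$. The inequality
\[
 |\omega_2(\bar v_{-\xi},w_\zeta)|\le\|\Phi(v_\xi)\|_\omega\|\Phi(w_\zeta)\|_\omega
\]
then shows that $\omega_2$, and hence $\Delta$, is smooth on $\cO\times\cO$. This is excluded. So there are $v$, $L$ and $\xi^{(k)}$ with $\lambda_k:=|\xi^{(k)}|\to\infty$ and $\|\Phi(v_{\xi^{(k)}})\|_\omega\ge\lambda_k^{-L}$. For large $k$ we must have $\xi^{(k)}_0>0$. Thus $f_k':=\bar v_{-\xi^{(k)}}$ has negligible $\|\Phi(f'_k)\|_\omega$, and
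\[
 \Delta(f_k',\bar f_k')=\|\Phi(\bar f_k')\|_\omega^2-\epsilon\|\Phi(f_k')\|_\omega^2\ge\tfrac12\lambda_k^{-2L}
\]
for large $k$. Dividing $f_k'$ by the square root of this number gives a moderate sequence $f_k$ with properties 1 and 2. Property 3 follows from $|\omega_2(f_k,f_k)|\le\|\Phi(\bar f_k)\|_\omega\|\Phi(f_k)\|_\omega$ and from the smoothness of $\Delta(\cdot,h)$.
\end{proof}

The next proposition is the central step. Note that the support of $e$ is arbitrary.

\begin{pro}\label{key}
Let $\omega\in\cS$, let $\cO$ be open and nonvoid, and let $e\in\Gamma_0(E)$. There are Bogoliubov automorphisms $\alpha_k$ and sections $h_k\in\Gamma_0(E,\cO)$ such that the states $\omega^{(k)}=\omega\circ\alpha_k$ have the following properties:
\begin{enumerate}
 \item $\omega^{(k)}\in\cS$ and $\omega^{(k)}\to\omega$. If $\omega$ lies in $\cS_q$ or $\cS_{pq}$, so does $\omega^{(k)}$, and the convergence holds in the fine topology.
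 \item $\|c\,(\Phi(h_k)-\Phi(e))\|_{\omega^{(k)}}\to0$ for every $c\in\cA$.
\end{enumerate}
\end{pro}

\begin{proof}
Take $f_k$ from lemma \ref{annih} and put
\begin{gather*}
 \nu_k=\|\Phi(f_k)\|_\omega,\qquad \delta_k=\nu_k^{1/4}+e^{-\lambda_k},\qquad h_k=\delta_k^{-1}f_k,\\
 Q_k=\Phi(\bar f_k)\Phi(e)-\Phi(\bar e)\Phi(f_k)=-Q_k^* .
\end{gather*}
The sequence $\delta_k$ is positive and negligible. The relations of $\cA$ give $[\Phi(h),Q_k]=\Phi(T_kh)$, where
\[
 T_kh=\Delta(h,\bar f_k)\,e+\epsilon\Delta(h,e)\,\bar f_k-\Delta(h,\bar e)\,f_k-\epsilon\Delta(h,f_k)\,\bar e .
\]
The operator $T_k$ has finite rank, commutes with the conjugation, and satisfies $\Delta(T_kh,h')+\Delta(h,T_kh')=0$. Hence $S_k=\exp(\delta_kT_k)$ commutes with the conjugation and preserves $\Delta$. It defines automorphisms $\alpha_k$ of $\cA$ and $\cF$ with $\alpha_k(\Phi(h))=\Phi(S_kh)$.

Write $T_k=\sum_{i=1}^4v_i\,\ell_i(\cdot)$, suppressing the index $k$ on the right. The $v_i$ are moderate test sections, and by (\ref{smoothing}) the $\ell_i$ are moderate in $\Gamma(E^*)$. The matrix $(\ell_i(v_j))$ is moderate, so summing the exponential series gives
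\begin{equation}\label{expand}
 S_k=1+\delta_kT_k+\delta_k^2\sum_{i,j}c_{ij}\,v_i\,\ell_j(\cdot)=1+\sum_iv_i\,\ell_i'(\cdot),
\end{equation}
with moderate numbers $c_{ij}$ and negligible $\ell_i'\in\Gamma(E^*)$.

We have $\omega_p^{(k)T}=\omega_p^T\circ S_k^{\otimes p}$. By (\ref{expand}), $\omega_p^{(k)T}-\omega_p^T$ is a finite sum of tensor products. Each consists of at least one factor $\ell_i'$ and of the kernel obtained from $\omega_p^T$ by inserting the corresponding $v_i$. That kernel is smooth and moderate; for $p=2$ this is (\ref{smoothing}). Thus $\omega^{(k)}\in\cS$ and $\omega^{(k)}\to\omega$.

Bogoliubov automorphisms preserve $\cS_q$ and $\cS_{pq}$ once they preserve the Hadamard condition. For quasifree $\omega$ the operator $iQ_k$ is quadratic in creation and annihilation operators. The vectors of finite particle number are analytic for it, and the unitary $\exp(\delta_k\overline{Q_k})$ implements $\alpha_k$. Therefore
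\[
 \|\omega^{(k)}-\omega\|\le2\,\|\exp(\delta_k\overline{Q_k})\Omega-\Omega\|\le2\delta_k\|Q_k\|_\omega\to0 .
\]
This proves the first assertion.

By lemma \ref{annih} the sequence $T_kf_k-e$ is negligible. It follows from (\ref{expand}) that
\[
 S_k(h_k-e)=h_k+n_k
\]
with a negligible sequence $n_k$. For fixed $c$ the element $\alpha_k(c)$ is a polynomial of fixed degree in fields smeared with moderate sections. Hence $\|\alpha_k(c)\Phi(n_k)\|_\omega\to0$. By the Cauchy-Schwarz inequality,
\[
 \|\alpha_k(c)\Phi(h_k)\|_\omega^2\le\delta_k^{-2}\,\nu_k\,\|\alpha_k(c^*c)\Phi(f_k)\|_\omega\le\nu_k^{1/2}\,\|\alpha_k(c^*c)\Phi(f_k)\|_\omega ,
\]
which is negligible as well. Since $\|c\,\Phi(h_k-e)\|_{\omega^{(k)}}=\|\alpha_k(c)\Phi(h_k+n_k)\|_\omega$, the second assertion follows.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $(E,\epsilon,\Delta)$ be a nowhere smooth linear field theory on a time-oriented Lorentzian manifold. The states with the Reeh-Schlieder property form a dense $G_\delta$-subset of each of the spaces $\cS$, $\cS_q$ and $\cS_{pq}$. For $\cS_q$ and $\cS_{pq}$ this also holds in the fine topology.
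\end{theorem}

\begin{proof}
Let $\mathcal X$ be one of the three complete spaces of lemma \ref{complete}. For a nonvoid open set $\cO$, elements $b,c\in\cA$ and $r>0$ define
\[
 \cU(\cO,b,c,r)=\{\omega\in\mathcal X:\ \|c(a-b)\|_\omega<r\ \textrm{ for some }a\in\cA(\cO)\}.
\]
This set is open, already in the topology induced by $\cS$. We show by induction on the degree of a monomial $b$ that it is dense for all $c$ and $r$. For $b=\mathbf 1$ one takes $a=\mathbf 1$.

Let $b=\Phi(e)b'$ and let $\mathcal N\subset\mathcal X$ be open and nonvoid. By the induction hypothesis, applied with $c\,\Phi(e)$ in place of $c$, there are $\omega\in\mathcal N$ and $a'\in\cA(\cO)$ with
\[
 \|c\,\Phi(e)(a'-b')\|_\omega<r .
\]
Moving $\Phi(e)$ to the right by means of the commutation relations we get $\Phi(e)a'=a''\Phi(e)+a'''$ with $a'',a'''\in\cA(\cO)$. Take $\omega^{(k)}$ and $h_k$ from proposition \ref{key} and set $a_k=a''\Phi(h_k)+a'''\in\cA(\cO)$. Then
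\[
 c(a_k-b)=c\,a''\,(\Phi(h_k)-\Phi(e))+c\,\Phi(e)(a'-b').
\]
The $\omega^{(k)}$-seminorm of the first term tends to zero. That of the second tends to $\|c\,\Phi(e)(a'-b')\|_\omega<r$. For large $k$ we thus have $\omega^{(k)}\in\mathcal N\cap\cU(\cO,b,c,r)$, which completes the induction.

Now let $\cO$ run through a countable base of $M$, let $b$ run through the monomials formed from a countable sequentially dense subset of $\Gamma_0(E)$, and let $j\in\mathbb N$. Since the $\omega_p$ are distributions, the span of these monomials is $\|\cdot\|_\omega$-dense in $\cA$ for every $\omega\in\cS$. Hence the intersection of the sets $\cU(\cO,b,\mathbf 1,1/j)$ is exactly the set of states in $\mathcal X$ with the Reeh-Schlieder property. By Baire's theorem it is dense. The statements about $\cS_q$ and $\cS_{pq}$ in the coarser topology follow, because the sets $\cU$ are open there too.
\end{proof}

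\begin{rem}\label{gauge}\rm
For charged fields one may restrict to gauge invariant states. Suppose that $E=E_+\oplus E_-$, that the conjugation interchanges the summands, and that the action of $U(1)$ by $e^{\pm i\theta}$ on $E_\pm$ preserves $\Delta$. Suppose also that there is a charge conjugation, that is a linear bundle automorphism $C$ which interchanges $E_\pm$, commutes with the conjugation and preserves $\Delta$. Then theorem \ref{main} holds for the closed subsets of $U(1)$-invariant states.

Indeed, in lemma \ref{annih} the section $v$ can be taken in one of the summands. The sequence $Cf_k$ has the same properties as $f_k$, because $\omega_2\circ(C\otimes C)-\omega_2$ is smooth. It suffices to consider sections $e$ of one summand, and we can then choose $f_k$ in the same summand. This makes $Q_k$ gauge invariant, and the proof goes through unchanged.
\end{rem}

\section{The Klein-Gordon field on perturbed spacetimes}

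In this section we consider the real scalar field with operator $P_g=\square_g+m^2$, $m\ge0$. Here $E$ is the trivial line bundle and $-i\Delta$ is the kernel of the causal propagator.

\subsection{Generic metrics}

Let $(M,\hat g)$ be globally hyperbolic, $n\ge3$, and let $t:M\to\rz$ be a surjective Cauchy temporal function. We call a Lorentzian metric $g$ \emph{narrow} if all $g$-causal vectors are $\hat g$-timelike. Such a metric is globally hyperbolic, and the level sets of $t$ are spacelike Cauchy surfaces for it. Every globally hyperbolic metric is narrow for a suitable $\hat g$ (\cite{BM}).

Fix a narrow metric $g_0$, and let $\cG$ be the set of narrow metrics which equal $g_0$ on $\{t\le0\}$. We give $\cG$ the topology of $C^\infty$-convergence on compact sets. It is a $G_\delta$-subset of a closed affine subspace of a Fr\'echet space, and hence a Baire space.

Let $\omega_0$ be a quasifree Hadamard state on $(M,g_0)$ with one particle map $K_0:C_0^\infty(M)\to H$. For $g\in\cG$ let $\omega_g$ be the quasifree state on $(M,g)$ which agrees with $\omega_0$ on $\{t<0\}$. It is again a Hadamard state (\cite{FNW,Few}). Its one particle map is
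\[
 K_gf=K_0\big(f-P_g(\chi\,G_g^-f)\big),
\]
where $G_g^-f$ is the solution of $P_gu=f$ supported in the past of $\supp f$, and $\chi=\chi(t)$ is smooth, equal to $0$ for $t\le-2$ and to $1$ for $t\ge-1$. We use the following properties.
\begin{enumerate}
 \item[(a)] $K_gP_g=0$. If $g'=g$ on $\{t\le\tau\}$ and $\supp f\subset\{t\le\tau\}$, then $K_{g'}f=K_gf$.
 \item[(b)] Given $g$ and a compact set $C$, there are $r$, $c$ and a compact set $C'$ such that for all $g'$ near $g$ and all $f$ supported in $C$,
 \[
  \|K_{g'}f\|\le c\|f\|_{C^r},\qquad\|K_{g'}f-K_gf\|\le c\|g'-g\|_{C^r(C')}\|f\|_{C^r}.
 \]
 \item[(c)] Let $a_\lambda$ be bounded in $C_0^\infty(M)$ and let $\varphi$ be real with $d\varphi\in V_-$ on a compact set containing the supports. Then $K_g(e^{i\lambda\varphi}a_\lambda)$ is negligible as $\lambda\to\infty$.
\end{enumerate}
Property (a) is clear from the formula for $K_g$. Property (b) follows from the energy estimates on the compact set $J^-_{\hat g}(C)\cap\{t\ge-2\}$. Property (c) holds because $\|K_g(e^{i\lambda\varphi}a_\lambda)\|^2$ tests the two-point function in the directions $(d\varphi,-d\varphi)$, which are not in its wavefront set.

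\begin{theorem}\label{generic}
Suppose that $\omega_0$ has the Reeh-Schlieder property. Then the metrics $g$ for which $\omega_g$ has the Reeh-Schlieder property form a dense $G_\delta$-subset of $\cG$.
\end{theorem}

By \cite{Stro} the hypothesis holds if $(M,g_0)$ is connected and stationary and $\omega_0$ is a quasifree Hadamard ground- or KMS-state. For the Hadamard property of such states see \cite{SV}.

\begin{proof}
Let $\mathcal B$ be a countable base of $M$ closed under finite unions. For nonvoid $\cO\in\mathcal B$ and $\psi\in H$ put $d_{\cO,\psi}(g)=\mathrm{dist}(\psi,K_gC_0^\infty(\cO))$. By (b) this function of $g$ is upper semicontinuous. As $H$ is separable, the set in the theorem is a $G_\delta$.

The points of continuity of a semicontinuous function form a residual set, and $d_{\cO,\psi}$ is 1-Lipschitz in $\psi$. So for $g$ in a dense subset of $\cG$ all functions $d_{\cO,\psi}$ are continuous at $g$. Fix such a $g$. It has the following property for $\cO\in\mathcal B$:
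\begin{equation}\label{closed}
 g_\lambda\to g,\quad f_\lambda\in C_0^\infty(\cO),\quad K_{g_\lambda}f_\lambda\to\psi'\quad\Longrightarrow\quad\psi'\in\overline{K_gC_0^\infty(\cO)} .
\end{equation}
Let $\psi\in H$ be orthogonal to $K_gC_0^\infty(\cO_0)$, where $\cO_0$ is open and nonvoid. We must show that $\psi=0$. The distribution $u=\langle\psi,K_g\,\cdot\,\rangle$ solves $P_gu=0$. Let $Z\supset\cO_0$ be the complement of its support. By (a) and the hypothesis on $\omega_0$ it suffices to show that $Z$ meets $\{t<0\}$.

\emph{We claim that a past directed null geodesic $\gamma$ which starts in $Z$ stays in $Z$ as long as $t>0$.} Otherwise there is a first point $q\notin Z$ on $\gamma$, with $t(q)>0$. Near $q$ choose a real solution $\varphi$ of the eikonal equation such that $d\varphi\in V_-$ and $\gamma$ is an integral curve of the gradient of $\varphi$. Choose coordinates $(t,y)$ in which these integral curves are the lines $y=\mathrm{const}$, and $\gamma$ is $y=0$. Put $t'=t-t(q)$. For small $\tau>0$ and a small ball $B$ about $0$, the box $\{|t'|\le2\tau\}\times\overline B$ lies in $\{t>0\}$, and its part with $t'\ge\tau$ lies in a set $\cO\in\mathcal B$ with $\cO\subset Z$.

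Solving the transport equations of geometric optics gives amplitudes $a_\lambda=a_0+O(\lambda^{-1})$ in $C^\infty$ such that $P_g(e^{i\lambda\varphi}a_\lambda)$ is negligible on the box. We can take them to vanish for $y$ outside a compact subset of $B$, with $a_0$ real and $a_0(q)\ne0$. Let $\vartheta(t')$ equal $1$ for $|t'|\le\tau$ and be supported in $|t'|<2\tau$. For $w_\lambda=\vartheta e^{i\lambda\varphi}a_\lambda$ we have
\[
 P_gw_\lambda=f_\lambda^++f_\lambda^-+r_\lambda .
\]
Here $r_\lambda$ is negligible, $f^\pm_\lambda$ is supported in the part $\pm t'\ge\tau$ of the box, and $\lambda^{-1}e^{-i\lambda\varphi}f_\lambda^\pm$ is bounded in $C_0^\infty$. By (c), $K_gf_\lambda^-$ is negligible. With $r$ as in (b) for the box, define the negligible sequence
\[
 \delta_\lambda=\big(\|K_gf_\lambda^-\|+\|r_\lambda\|_{C^r}\big)^{1/2}+e^{-\lambda}.
\]

Let $U$ be a connected open neighbourhood of $q$ in $\{|t'|<\tau\}\times B$ on which $a_0\ne0$. Let $X$ be a real vector field with compact support in $U$. There is a real symmetric $g$-traceless tensor $b^{ij}$, supported in $U$, with $a_0\,b\,d\varphi=X$. To see this, take any symmetric solution with the same support as $X$ and subtract a multiple of $Y\otimes Y$, where $Y$ is a spacelike vector field with $Y\varphi=0$. Such a $Y$ exists since $n\ge3$. Define
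\[
 g_\lambda^{-1}=\exp\big(\delta_\lambda\sin(\lambda\varphi)\,b\,g\big)\,g^{-1}.
\]
For large $\lambda$ the metric $g_\lambda$ lies in $\cG$. It has the same volume element as $g$, and $g_\lambda-g$ is negligible and supported in $U$. Moreover,
\[
 (P_{g_\lambda}-P_g)w_\lambda=\tfrac12\lambda\delta_\lambda\dv\big((e^{2i\lambda\varphi}-1)X_\lambda\big)+\delta_\lambda^2\,s_\lambda ,
\]
where $s_\lambda$ is moderate and $X_\lambda=a_\lambda\,b\,d\varphi+(i\lambda)^{-1}b\,da_\lambda$ tends to $X$ in $C_0^\infty$.

Insert these formulas into $K_{g_\lambda}P_{g_\lambda}w_\lambda=0$ and divide by $\frac12\lambda\delta_\lambda$. By (a) we have $K_{g_\lambda}f_\lambda^-=K_gf_\lambda^-$. The terms with $f_\lambda^-$, $r_\lambda$ and $s_\lambda$ therefore tend to zero by the choice of $\delta_\lambda$ and by (b). The term with $e^{2i\lambda\varphi}$ tends to zero by (b) and (c). We are left with
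\[
 K_{g_\lambda}\big(2\lambda^{-1}\delta_\lambda^{-1}f_\lambda^+\big)\to K_g\dv X .
\]
Since $u$ vanishes on $\cO$, (\ref{closed}) gives $u(\dv X)=0$. As $X$ was arbitrary, $u$ is constant on $U$. But $U$ meets $Z$, so $u=0$ on $U$. This contradicts $q\notin Z$ and proves the claim.

If $\cO_0$ meets $\{t<0\}$ we are done. Otherwise the past directed null geodesics starting in $\cO_0\cap\{t>0\}$ sweep out an open set, which contains a point $q$ with $t(q)=0$. By the claim, $u$ vanishes on the part $t>0$ of a neighbourhood of $q$. By local uniqueness in the Cauchy problem it vanishes near $q$. Hence $Z$ meets $\{t<0\}$.
\end{proof}

\subsection{An in-vacuum without the Reeh-Schlieder property}

From now on we work on $\rz^4$ with coordinates $(t,\bx)=(t,x,y,z)$ and Minkowski metric $\eta$.

\begin{theorem}\label{invac}
Let $m\ge0$ and let $\cO\subset\rz^4$ be open and nonvoid. There are smooth globally hyperbolic metrics $g_j$, equal to $\eta$ outside a fixed compact subset of $\cO$ and converging to $\eta$ in $C^\infty$, with the following property. The state on $(\rz^4,g_j)$ which agrees with the Minkowski vacuum in the past does not have the Reeh-Schlieder property. The same holds with the vacuum replaced by the usual quasifree KMS-state of any temperature.
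\end{theorem}

Let $\mathcal P$ be the space of solutions
\[
 u(t,\bx)=\int c(\bk)\,e^{i(k_0t-\bk\cdot\bx)}\,d\bk,\qquad k_0=\sqrt{\bk^2+m^2},\quad c\in C_0^\infty(\rz^3\setminus\{0\}).
\]
They are of the form $\langle\psi,K_0\,\cdot\,\rangle$, where $K_0$ is the one particle map of the vacuum. We recall the following classical fact.

\begin{lem}\label{runge}
$\mathcal P$ is $C^\infty$-dense in the space of all smooth complex solutions of $P_\eta u=0$.
\end{lem}

\begin{proof}
Let $(a,b)$ be a pair of compactly supported distributions on $\rz^3$ which annihilates the Cauchy data of $\mathcal P$. Then $\hat a+ik_0\hat b=0$ on $\rz^3\setminus\{0\}$, so $\hat a^2+(\bk^2+m^2)\hat b^2=0$ on $\cz^3$. For fixed real $(k_2,k_3)\ne0$ the factor $\bk^2+m^2$ has simple zeros in $k_1$. Comparing the parity of the orders of vanishing shows that $\hat b=0$ on this complex line. Hence $a=b=0$, and the Hahn-Banach theorem applies.
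\end{proof}

\begin{proof}[Proof of theorem \ref{invac}]
We construct $g_j$ together with a solution $U_j$ of $P_{g_j}U_j=0$ which equals a nonzero element of $\mathcal P$ in the past and vanishes on a nonvoid open set. Then $U_j=\langle\psi,K_{g_j}\cdot\,\rangle$ with $\psi\ne0$, so the in-vacuum does not have the Reeh-Schlieder property. The KMS two-point functions dominate that of the vacuum as positive forms. Thus $U_j$ also defines a nonzero continuous functional on their one particle spaces, and the same conclusion holds. By translation and dilation it suffices to carry out the construction for all sufficiently small $m\ge0$, with $g_j-\eta$ supported in
\[
 R_5,\qquad\textrm{where}\quad R_l:=[-2,-1]\times[-l,l]^3 .
\]

\emph{A model solution.} Choose a real $F\in C^\infty(\rz)$ with $F=0$ on $[-\frac12,\frac12]$, $F'\ge0$, and $F'>0$ on $(-\infty,-1]$. The function $F(t+x)-F(t-x)$ has positive $x$-derivative for $t\le-1$. Let $\phi(t,x)$ solve $(\partial_t^2-\partial_x^2+m^2)\phi=0$ with the same Cauchy data at $t=0$. For small $m$ we still have $\partial_x\phi>0$ on $[-2,-1]\times[-5,5]$. Put
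\[
 v=\phi(t,x)+i\phi(t,y).
\]
This is a solution whose Cauchy data at $t=0$ vanish for $|\bx|\le\frac12$. On $R_5$ we have $\partial_zv=0$, while $\partial_xv$ and $\partial_yv$ form a basis of $\cz$ over $\rz$.

\emph{Approximate solutions.} By lemma \ref{runge} there are $u_j\in\mathcal P$ with $u_j\to v$. Let $\theta(\bx)$ be supported in $|\bx|<\frac12$ and equal to $1$ for $|\bx|\le\frac14$. Let $w_j$ be the solution whose Cauchy data at $t=0$ are $\theta$ times those of $u_j$. Then $w_j\to0$ in $C^\infty$. Let $\vartheta(t)$ equal $0$ to the left and $1$ to the right of $I=[-\frac74,-\frac54]$, and put
\[
 \tilde u_j=u_j-\vartheta w_j,\qquad f_j=P_\eta\tilde u_j .
\]
Then $\tilde u_j\to v$, and $\tilde u_j=0$ on $\cO_0=\{|t|+|\bx|<\frac14\}$. The error $f_j$ tends to zero in $C^\infty$ and is supported in $I\times\{|\bx|\le\frac94\}$.

\emph{Absorbing the error into the metric.} Let $\kappa\in C_0^\infty((-5,5)^3)$ be real and equal to $1$ on $[-4,4]^3$. For large $j$ the derivatives $\partial_x\tilde u_j$ and $\partial_y\tilde u_j$ form a real basis of $\cz$ on $R_5$. So there are real functions $a_j,b_j\to0$ on $R_5$ with $(\partial_z+a_j\partial_x+b_j\partial_y)\tilde u_j=0$. On the slab $-2\le t\le-1$ put
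\[
 Y_j=\partial_z+\kappa(a_j\partial_x+b_j\partial_y).
\]
From here on $\dv$ and $\nabla$ refer to the spatial variables. Solve the transport equation $\dv(\rho_jY_j)=f_j$ with $\rho_j=0$ for $z\le-3$. The complex function $\rho_j$ vanishes for $t\notin I$ and tends to zero in $C^\infty(R_5)$. Let $W_j$ be the real combination of $\partial_x$ and $\partial_y$ determined on $R_5$ by $W_j\tilde u_j=\kappa\rho_j$, extended by zero. Define real symmetric $3\times3$ matrices
\begin{gather*}
 A_j'=\mathbf 1+Y_j\otimes W_j+W_j\otimes Y_j,\qquad A_j=A_j'+s_j\,Y_j\otimes Y_j,\\
 s_j=\frac{(\det A_j')^{-1}-1}{Y_j\cdot(A_j')^{-1}Y_j}.
\end{gather*}
Then $\det A_j=1$, $A_j=\mathbf 1$ outside $I\times[-5,5]^3$, and $A_j\to\mathbf 1$ in $C^\infty$. The metric $g_j=dt^2-d\bx\cdot A_j^{-1}d\bx$ is globally hyperbolic, and $P_{g_j}=\partial_t^2-\dv A_j\nabla+m^2$.

On $R_4$ we have $Y_j\tilde u_j=0$, so $(A_j-\mathbf 1)\nabla\tilde u_j=\rho_jY_j$ and hence $P_{g_j}\tilde u_j=0$ there. Thus $P_{g_j}\tilde u_j$ is supported in $I\times\{|\bx|\ge4\}$. Let $U_j$ be the exact solution which equals $u_j$ for $t\le-2$. For large $j$ the speed of propagation is at most $\frac32$, so $U_j=\tilde u_j$ for $t\le\frac14$ and $|\bx|<1$. In particular $U_j=0$ on $\cO_0$, whereas $u_j\ne0$.
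\end{proof}

\subsection{Failure of the tube theorem}

\begin{theorem}\label{slab}
Let $m\ge0$. There are smooth Lorentzian metrics $g$ on $\rz^4$, arbitrarily close to $\eta$ uniformly with any number of derivatives and equal to $\eta$ for $|x|\ge1$, for which $P_gu=0$ has a smooth real solution with
\[
 \supp u=\{|x|\le1\}.
\]
Both $g$ and $u$ are independent of $z$ and $2\pi$-periodic in $t$ and $y$.
\end{theorem}

\begin{proof}
In this proof $\nabla$, $\dv$ and the scalar product are the Euclidean ones in the variables $(t,x,y)$. Let $N$ be a large integer and $s=N/(1-x^2)$ for $|x|<1$. Constants $C_r$ will be independent of $N$ and $k$. We have $|\partial_x^rs|\le C_rs^{r+1}$, and $|\partial_xs|\ge1$ where $s\ge N+\frac14$. For integers $k\ge N$ put
\begin{gather*}
 a_k(x)=\exp\big(-s^4-k^2(s-k)^2\big),\qquad\theta_k=2^k\big(t+(-1)^ky\big),\\
 u_k=a_k\cos\theta_k,\qquad Y_k=\tfrac12\big(\partial_t+(-1)^k\partial_y\big).
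\end{gather*}
Then $Y_k\theta_k=2^k$, $Y_{k\pm1}\theta_k=0$ and $(\partial_t^2-\partial_y^2)u_k=0$. Where $|s-k|\le1$ the $r$-th derivative of $\log a_k$ is bounded by $k^{C_r}$. If in addition $s\ge N+\frac14$, then $|a_k'|\ge a_k$, and therefore
\begin{equation}\label{grad}
 |\nabla u_k|^2\ge(a_k')^2\cos^2\theta_k+4^ka_k^2\sin^2\theta_k\ge a_k^2 .
\end{equation}

\emph{An operator for which each mode is a solution.} Let $\tilde\chi\in C_0^\infty((-1,1))$ equal $1$ on $[-\frac34,\frac34]$, and define
\begin{gather*}
 c_k(x)=\tilde\chi(s-k)\,4^{-k}\big(m^2-a_k''/a_k\big),\\
 L=\partial_t^2-\partial_x^2-\partial_y^2+\sum_{k\ge N}c_kY_k^2+m^2 .
\end{gather*}
Where $|s-k|\le\frac34$ only $c_{k-1}$, $c_k$ and $c_{k+1}$ can be nonzero, so $Lu_k=0$ there. The $r$-th derivative of $c_k$ is bounded by $4^{-k}k^{C_r}$.

\emph{Gluing the modes.} Let $\chi$ be smooth, equal to $1$ on $[-\frac23,\frac23]$ and supported in $[-\frac34,\frac34]$. Put
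\[
 u=\sum_{k\ge N}\chi(s-k)\,u_k\quad\textrm{for }|x|<1,\qquad u=0\quad\textrm{for }|x|\ge1 .
\]
The factor $e^{-s^4}$ makes $u$ smooth. For each fixed $x\in(-1,1)$ it is a nonzero trigonometric polynomial in $(t,y)$, so its support is as stated. We have $Lu=\sum_kr_k(x)\cos\theta_k$, where $r_k=-[\partial_x^2,\chi(s-k)]a_k$ is supported in
\[
 J_k=\{\tfrac23\le|s-k|\le\tfrac34\}.
\]
These sets are pairwise disjoint. Thus
\[
 Lu=\dv X,\qquad X=\sum_{k\ge N}2^{-k}r_k\sin\theta_k\;\partial_t .
\]

\emph{Absorbing the error.} On a component of $J_k$ let $l=k\pm1$ be the integer nearest to $s$. There $|s-l|\le\frac13$, $s\ge N+\frac14$ and $u=u_l+\chi(s-k)u_k$. Moreover,
\[
 a_k/a_l\le\exp\big(-\tfrac49k^2+\tfrac19(k+1)^2\big)\le e^{-k^2/4}.
\]
Together with (\ref{grad}) this gives $|\nabla u|\ge a_l/2$ on $J_k$, if $N$ is large. The derivatives of order $r$ of $\nabla u/a_l$ are bounded there by $2^{C_rk}$, and those of $X/a_l$ by $2^{C_rk}e^{-k^2/4}$. Define a symmetric matrix by
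\[
 B=-\frac{X\otimes\nabla u+\nabla u\otimes X}{|\nabla u|^2}+\frac{X\cdot\nabla u}{|\nabla u|^4}\,\nabla u\otimes\nabla u
\]
on $\bigcup_kJ_k$, and by zero elsewhere. Then $B\nabla u=-X$. The formula does not change when $X$ and $\nabla u$ are both divided by $a_l$. So the derivatives of order $r$ of $B$ on $J_k$ are bounded by $2^{C_rk}e^{-k^2/4}$, after enlarging $C_r$.

It follows that the matrix
\[
 A=\mathrm{diag}(1,-1,-1)+\sum_{k\ge N}c_k\,Y_k\otimes Y_k+B
\]
extends smoothly by $\mathrm{diag}(1,-1,-1)$ to $|x|\ge1$. It tends to this constant matrix uniformly with all derivatives as $N\to\infty$. Since $c_k$ depends only on $x$, we get
\[
 \dv(A\nabla u)+m^2u=Lu-\dv X=0 .
\]
Finally let $g^{-1}$ be block diagonal, with block $A$ in the variables $(t,x,y)$ and $g^{zz}=-1/\det A$. Then $\det g=-1$, so $\square_g=\partial_ig^{ij}\partial_j$ and $P_gu=0$.
\end{proof}

For large $N$ these metrics are globally hyperbolic, with Cauchy surfaces $t=\mathrm{const}$. Recall that the timelike envelope of a region contains all points reached by deforming timelike curves in the region through timelike curves with fixed endpoints (\cite{SW}).

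\begin{cor}\label{tube}
Let $g$ be as in theorem \ref{slab} and close to $\eta$. In the following statements $\pi$ is any nonzero representation of the Weyl algebra $\cF$ of the spacetime in question.
\begin{enumerate}
 \item On $(\rz^4,g)$ there is a bounded open set $\cO$, with timelike envelope $\cO_T$, such that $\pi(\cF(\cO))''\ne\pi(\cF(\cO_T))''$.
 \item On the quotient obtained by taking $y$ and $z$ modulo $2\pi$, the infinite tube $\cO=\{x>1\}$ satisfies $\pi(\cF(\cO))''\ne\pi(\cF)''$.
\end{enumerate}
\end{cor}

\begin{proof}
On the quotient $u$ has compactly supported Cauchy data. It is therefore obtained by applying the causal propagator to a real test function $f$. The Weyl operator $W(f)$ commutes with $W(h)$ if $\int uh=0$, and $\pi(W(f))$ fails to commute with $\pi(W(h))$ if $\int uh\notin2\pi\mathbb Z$. So $\pi(W(f))$ commutes with $\pi(\cF(\cO))$ but not with $\pi(\cF)$.

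For the first statement let $\cO\subset\{x>1\}$ be a bounded neighbourhood of the segment $\{|t|\le3,\ \bx=(2,0,0)\}$. Its envelope contains a neighbourhood of the point $t=0$, $\bx=(\frac12,0,0)$, which lies in $\supp u$. Cut off the Cauchy data of $u$ outside a large ball. This does not change $u$ on $\cO$ or near that point, and the same argument applies.
\end{proof}

The second statement shows that the one-parameter group in the tube theorem of \cite{Stro} cannot be replaced by a discrete group of time translations.

\section{Examples of linear field theories}

Let $(M,g)$ be an oriented, time-oriented, globally hyperbolic 4-dimensional Lorentzian manifold. We use the fields as they are set up in \cite[Section 5]{Stro}. In each case $\Delta$ is given, up to a constant factor, by the causal propagator $G$ of the field operator $P$. For the Dirac field it consists of two blocks, formed from $G$ and its conjugate.

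To see that these theories are nowhere smooth, let $\cO$ be open and nonvoid and let $\Sigma$ be a spacelike Cauchy surface meeting $\cO$. Suppose that $u$ is a distributional solution which is not smooth in $\cO$ and whose Cauchy data have compact support in $\Sigma\cap\cO$. Let $\chi$ be a smooth function passing from $0$ to $1$ in a sufficiently thin layer around $\Sigma$. Then $f=P(\chi u)$ has compact support in $\cO$, and $u=\pm Gf$. If the kernel of $G$ were smooth on $\cO\times\cO$, then $u$ would be smooth in $\cO$. It thus suffices to find such a solution $u$.

\medskip\noindent
{\bf The scalar field.} Here $P=\square_g+m^2$ with $m\ge0$. The Cauchy data are free, so $u$ exists. Pure quasifree Hadamard states exist by the deformation argument of \cite{FNW}, see also \cite{Ger}. For the complex field one takes two copies.

\medskip\noindent
{\bf The Dirac field.} The bundle $E$ is the sum of the spinor bundle and its dual, with the Dirac conjugation, and $m\ge0$. Again the Cauchy data are free. Pure gauge invariant quasifree Hadamard states are constructed in \cite{GS} for spacetimes of bounded geometry. The deformation argument given there carries them to $(M,g)$ by an isomorphism of the field algebras, which preserves purity. Remark \ref{gauge} applies to this field and to the complex scalar field.

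\medskip\noindent
{\bf The Proca field.} Here $P=\delta d+m^2$ acts on 1-forms and $m>0$. Take $u=\delta\beta$, where $\beta$ is a 2-form solving $(\square_g+m^2)\beta=0$. We let $\beta$ vanish on $\Sigma$ and give its normal derivative a non-smooth mixed component. Then $u$ is a solution of the required kind. A quasifree Hadamard state is constructed in \cite{MMV}, see also \cite{Few}, by transporting the ground state of an ultrastatic spacetime with an isomorphism. That ground state is pure. Indeed, its one particle Hamiltonian is bounded below by $m$, so every closed real subspace invariant under the time evolution is complex. Hence the real sections have dense image in the one particle space, which is the criterion for purity (\cite{KW}).

\medskip
Theorem \ref{main} now gives the following.

\begin{cor}\label{final}
Let $(M,g)$ be any smooth, oriented, time-oriented, globally hyperbolic 4-dimensional Lorentzian manifold. Consider one of the following fields:
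\begin{itemize}
 \item the real or complex scalar field of mass $m\ge0$,
 \item the Proca field of mass $m>0$,
 \item the Dirac field of mass $m\ge0$.
\end{itemize}
Then there is a pure quasifree Hadamard state, gauge invariant for the charged fields, whose GNS-vector is cyclic for the von Neumann algebra of every nonvoid open region. Every Hadamard state is a limit in $\cS$ of Hadamard states with the Reeh-Schlieder property. Every pure quasifree Hadamard state is a norm limit of pure quasifree Hadamard states with this property, and these can be taken to be vector states in its own Fock representation.
\end{cor}

\end{document}
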